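\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,paralist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\lesa}{\lesssim}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\hh}{\mathfrak{h}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\setdefaultenum{(i)}{(a)}{1}{A}

\begin{document}

\title[On the Scattering Problem for Large Wave Maps]{On the Scattering Problem for Large Wave Maps in Three Space Dimensions}
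\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35L71, 35B40, 58J45}
\keywords{wave maps, scattering, soliton resolution, relativistic strings}

\begin{abstract}
We show that a global smooth wave map on $\RR^{1+3}$ with compactly supported data need not scatter, although the equation has no solitons. On every closed manifold of dimension at least $16$ we construct a metric and a wave map, in a prescribed homotopy class, such that all but an arbitrarily small part of the energy stays in a bounded region forever and concentrates on a prescribed oscillating Nambu--Goto string. In particular, soliton resolution fails along every sequence of times.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $\eta=\diag(-1,1,\ldots,1)$ be the Minkowski metric on $\RR^{1+n}$, and let $(N,g)$ be a closed Riemannian manifold. A wave map is a solution $u:\RR^{1+n}\to N$ of
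\begin{equation}\label{eq:wm}
\eta^{\mu\nu}\nabla_\mu\p_\nu u=0,
\end{equation}
where $\nabla$ is the pull-back of the Levi-Civita connection. Smooth solutions conserve the energy
\[
E(u)=\int_{\RR^n}e(u)\,dx,\qquad e(u)=\tfrac12\big(|\p_tu|_g^2+|\nabla_xu|_g^2\big).
\]
With respect to the scaling $u(t,x)\to u(\lambda t,\lambda x)$, the energy is critical if $n=2$ and supercritical if $n\geq3$.

The long time behaviour of small solutions is well understood. For $n\geq 2$, data which are small in the critical Besov space lead to global solutions which scatter. This is due to Tataru \cite{Tataru2001}, and a proof based on bilinear restriction estimates was found by Candy--Herr \cite{CH}. For the critical Sobolev space, see Tao \cite{Tao2001} and Tataru \cite{Tataru2005}. The question raised by these results is what a large global solution can do, other than scatter.

In dimension $n=2$, Sterbenz--Tataru \cite{ST} showed that a solution which does not scatter must produce a soliton, that is, a Lorentz transform of a harmonic map. The \emph{soliton resolution conjecture} predicts that a global solution is asymptotically a sum of modulated solitons and radiation. For equivariant maps into $\mathbb{S}^2$ this is a theorem of Duyckaerts--Kenig--Martel--Merle \cite{DKMM} and Jendrej--Lawrie \cite{JL}. For results without symmetry we refer to Grinis \cite{Grinis} and Colbrook \cite{Colbrook}.

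In dimension $n=3$ there are no solitons. Indeed, by Derrick's scaling argument \cite{Derrick}, every smooth harmonic map $\RR^3\to N$ of finite energy is constant, whatever the target. Singularities do form in finite time \cite{Shatah}, and they do so in a stable way \cite{Donninger,DM}. Soliton resolution therefore reduces to a simple alternative: \emph{a smooth finite energy solution either blows up in finite time or scatters}. In particular, homotopically nontrivial data should always blow up. This is the behaviour seen numerically for corotational maps by Bizo\'n--Chmaj--Tabor \cite{BCT}, and in the same symmetry class Dodson--Lawrie \cite{DL} proved scattering under an a priori bound on the critical norm. The large global solutions of \cite{CK,BD} are modelled on expanding self-similar solutions, and they also disperse.

In this paper we show that the alternative is false. We construct closed targets and smooth global wave maps on $[0,\infty)\times\RR^3$, with compactly supported data, whose local energy does not decay. The asymptotic state is a \emph{closed relativistic string}, which oscillates periodically. Every smooth embedded string occurs, and so does every homotopy class. See Theorem \ref{thm:main} for the precise statement. To our knowledge, these are the first global smooth finite energy wave maps in a supercritical dimension which do not scatter.

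The mechanism is the following. In each plane normal to the string, the solution is close to a harmonic sphere of width $\ep$. The energy of such a sphere is independent of $\ep$, and it acts as the tension of the string. On the other hand, the amplitude of the emitted radiation is a positive power of $\ep$. Hence a string which becomes thinner at an exponential rate can oscillate forever and keep almost all of its energy.

Let us compare this with related work. Concentration of nonlinear waves on timelike minimal surfaces was established by Jerrard \cite{Jerrard} for Ginzburg--Landau equations, see also \cite{CJ,dPJM}. There, the width is a small parameter in the equation, and the description is valid on a bounded time interval. For the focusing energy-critical wave equation, Chen--Holmer--Shen \cite{CHS} recently showed that a fixed finite list of solitons need not describe a solution at all large times. For that equation, resolution does hold along a sequence of times \cite{DJKM}. For our solutions it holds along no sequence, regardless of which profiles are allowed, see Corollary \ref{cor:sr}.

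The metric on the target is constructed together with the solution. We follow the strategy which Tao \cite{Tao2016} used to obtain finite time blow up for defocusing wave systems: one first finds a conserved stress-energy tensor, then a map, and only then the nonlinearity. The conservation law is the tangential part of \eqref{eq:wm}, cf.\ \cite{BE}, and no choice of target can circumvent it. The new difficulty is that our solutions have no scaling symmetry, so this law must be solved in a singular limit, and the infinite history of the solution must fit into a compact smooth manifold. For the latter we let the image spiral towards a compact set, a device which we borrow from Topping \cite{Topping} and Engelstein--Mendelson \cite{EM}. We emphasize that the method says nothing about a target which is fixed in advance, such as the round sphere.

The paper is organized as follows. In Section \ref{sec:result} we introduce strings, state the main theorem, and deduce the failure of soliton resolution. In Section \ref{sec:constr} we reduce the theorem to three building blocks. These are a free wave outside the string, a conserved stress-energy tensor inside it, and the target metric. They are constructed in Sections \ref{sec:ext}, \ref{sec:core} and \ref{sec:target}, respectively.

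\subsection{Notation}
From now on $n=3$. We write $\Box=\p_t^2-\Delta$, $\p u=(\p_tu,\nabla_xu)$ and $\TT=\RR/2\pi\ZZ$, and we sum over repeated indices. Greek indices refer to space-time coordinates. The \emph{horizontal} indices $a,b$ refer to coordinates $\xi=(\tau,\sigma)$ along the string, and the \emph{vertical} indices $i,j\in\{1,2\}$ to coordinates normal to it. We let $(m^{ab})=(m_{ab})=\diag(-1,1)$, and $y^\perp=(-y^2,y^1)$ for $y\in\RR^2$. The Euclidean metric is denoted by $g_{\mathrm{e}}$.

\section{Wave maps which converge to a string}\label{sec:result}

\subsection{Closed relativistic strings}

\begin{definition}
Let $X_\pm:\TT\to\RR^3$ be smooth with $|X_\pm'|=1$, and let
\[
X(\tau,\sigma)=\tfrac12\big(X_+(\sigma+\tau)+X_-(\sigma-\tau)\big).
\]
We call $X$ an \emph{embedded string} if $X(\tau,\cdot):\TT\to\RR^3$ is an embedding for every $\tau\in\RR$.
\end{definition}

This is the classical representation of a closed Nambu--Goto string in its rest frame \cite{KT}. The \emph{world sheet} $\Sigma\subset\RR^{1+3}$ is the image of $\mathbf{X}(\xi)=(\tau,X(\tau,\sigma))$. Since $\p_\tau X\cdot\p_\sigma X=0$ and $|\p_\tau X|^2+|\p_\sigma X|^2=1$, we have
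\begin{equation}\label{eq:ng}
\mathbf{X}^*\eta=\Omega\,(-d\tau^2+d\sigma^2),\qquad \Omega=|\p_\sigma X|^2>0,\qquad m^{ab}\p_a\p_b\mathbf{X}=0 .
\end{equation}
Thus $\Sigma$ is a timelike surface with zero mean curvature. Globally immersed examples can be found in \cite{NT,JNO}. We need to know that self-intersections can be avoided as well.

\begin{lemma}\label{lem:string}
Embedded strings exist.
\end{lemma}
\begin{proof}
Consider the closed immersed curves
\[
\alpha\mapsto(-\sin2\alpha,\tfrac12\cos\alpha,\sin\alpha),\qquad \beta\mapsto(\sin2\beta,\sin\beta,0).
\]
The first one is embedded. They have no oriented tangent direction in common, as this would require $\cos\alpha=0$ and $\cos2\beta=2|\cos\beta|$, which is impossible. Rescale both curves to length $2\pi$, and let $X_+$ and $Z$ be their parametrisations by arc length. For $k\in\NN$ let $X_-(\beta)=-k^{-1}Z(k\beta)$. Then $\p_\sigma X\neq0$.

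Suppose that for every $k$ some $X(\tau,\cdot)$ fails to be injective. Then there are $\alpha_k,\beta_k\in\TT$ and $0<\delta_k\leq\pi$ with
\[
X_+(\alpha_k+\delta_k)-X_+(\alpha_k)=k^{-1}\big(Z(\beta_k+k\delta_k)-Z(\beta_k)\big).
\]
The left hand side has length $\gtrsim\delta_k$, so $k\delta_k$ is bounded. Dividing by $\delta_k$ and passing to a subsequence, we obtain $X_+'(\alpha)=\int_0^1Z'(\beta+r\delta)\,dr$ for some $\alpha,\beta$ and $\delta\geq0$. An average of unit vectors has length one only if they all coincide. Hence $X_+'(\alpha)=Z'(\beta)$, a contradiction.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:main}
For every embedded string $X$ there is $c_0>0$ with the following property. Let $c>c_0$, let $N$ be a closed connected smooth manifold with $\dim N\geq16$, and let $p\in N$ and $\mathfrak{a}\in\pi_3(N,p)$. Then there are a smooth Riemannian metric $g$ on $N$ and a constant $\kappa>0$ such that, for every $\delta>0$, there exists a smooth wave map $u:[0,\infty)\times\RR^3\to(N,g)$ satisfying:
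\begin{enumerate}
\item The data $(u,\p_tu)(0)$ equal $(p,0)$ outside a ball, and $u(0)$ represents $\mathfrak{a}$.
\item For every $\zeta\in C_c(\RR^3)$,
\begin{equation}\label{eq:conc}
\lim_{t\to\infty}\Big(\int_{\RR^3}e(u)(t,x)\zeta(x)\,dx-\kappa\int_\TT\zeta\big(X(t,\sigma)\big)\,d\sigma\Big)=0 .
\end{equation}
\item $2\pi\kappa\leq E(u)\leq2\pi\kappa+\delta$.
\item $\|\p u(t)\|_{L^\infty}\approx e^{ct}$ for $t\geq0$.
\end{enumerate}
\end{theorem}

The second term in \eqref{eq:conc} is the energy distribution of a Nambu--Goto string with tension $\kappa$.

\begin{remark}
If $\mathfrak{a}=0$, the proof shows that $g$ can be taken to agree with any given metric outside an arbitrarily small neighbourhood of $p$. The number $16$ has not been optimised.
\end{remark}

\begin{remark}
The metric depends on $X$ and $c$, and we make no claim about stability. We do not know whether such solutions exist for the round sphere. The restriction to $n=3$ is also essential for our proof, which uses a periodic timelike minimal surface of codimension two.
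\end{remark}

\subsection{Failure of scattering and of soliton resolution}
By \eqref{eq:conc}, the energy in a large fixed ball converges to $2\pi\kappa>0$. In particular, no local energy decay estimate holds for wave maps on $\RR^{1+3}$ into general closed targets. To say more, embed $(N,g)$ isometrically into a Euclidean space.

\begin{corollary}\label{cor:sr}
Let $u$ be as in Theorem \ref{thm:main}. There is no sequence $t_k\to\infty$ along which
\begin{equation}\label{eq:sr}
\p u(t_k,x)=\p v(t_k,x)+\sum_{l=1}^{M}\lambda_{l,k}^{-\frac32}\,Q_l\Big(\frac{x-x_{l,k}}{\lambda_{l,k}}\Big)+o_{L^2}(1),
\end{equation}
where $v$ is a finite energy solution of $\Box v=0$, $M\geq0$, $Q_l\in L^2(\RR^3)$, $\lambda_{l,k}>0$ and $x_{l,k}\in\RR^3$.
\end{corollary}
\begin{proof}
Suppose that \eqref{eq:sr} holds. After passing to a subsequence, $t_k\to t_*$ modulo $2\pi$, $\lambda_{l,k}\to\lambda_l\in[0,\infty]$ and $x_{l,k}\to x_l\in\RR^3\cup\{\infty\}$. Choose a closed arc of the curve $X(t_*,\cdot)$ which contains no $x_l$, and let $A_r$ be its $r$-neighbourhood, for small $r>0$. By \eqref{eq:conc}, $\liminf_k\|\p u(t_k)\|_{L^2(A_r)}$ has a positive lower bound which is independent of $r$. On the other hand, $\p v(t_k)$ and the terms with $\lambda_l=0$ tend to zero in $L^2(A_r)$. The square of the norm of a term with $\lambda_l>0$ is the integral of $|Q_l|^2$ over a set of measure $O(r^2)$. For small $r$ this is a contradiction.
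\end{proof}

\section{Construction of the solution}\label{sec:constr}

\subsection{Coordinates near the string}
Modulo time translation by $2\pi$, the world sheet is an embedded torus in $\TT\times\RR^3$. It can be moved off itself by a spatial translation, so its oriented normal bundle has Euler number zero and is trivial. Let $n_1,n_2$ be an orthonormal frame of the (spacelike) normal bundle which is $2\pi$-periodic in $\tau$ and $\sigma$. For small $r_0>0$, the map
\[
(\xi,y)\mapsto\mathbf{X}(\xi)+y^in_i(\xi)
\]
defines coordinates on a \emph{tube} $\{|y|\leq r_0\}$, on which $t=\tau+O(|y|)$. Fix $L$ such that the tube is contained in $\{|x|<L\}$. Let $K_1,K_2$ be the shape operators and $\omega_a=\eta(\p_an_1,n_2)$. Then
\[
\eta=h_{ab}\,d\xi^ad\xi^b+|dy+\omega_ay^\perp d\xi^a|^2,
\]
where $h$ is the pull-back of $\Omega m$ under $1-y^iK_i$. By \eqref{eq:ng} we have $\tr K_i=0$. Therefore the volume density is
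\begin{equation}\label{eq:J}
J=\Omega\,\big(1+q(\xi,y)\big),\qquad q(\xi,y)=\det(y^iK_i),
\end{equation}
which contains no linear term in $y$. This is where the equation of the string enters. The inverse metric is $\eta^{-1}=h^{ab}D_a\otimes D_b+\p_{y^i}\otimes\p_{y^i}$, with $D_a=\p_a-\omega_ay^\perp\cdot\nabla_y$.

Next we magnify the tube. Let
\[
\ep=e^{-c\tau},\qquad Y=\ep^{-1}y,\qquad W=Y^1+iY^2 .
\]
Unless stated otherwise, components and derivatives now refer to the coordinates $(\xi,Y)$. In particular $\p_i=\p_{Y^i}$, and
\[
D_a=\p_a+(\Theta_aY)^i\p_i,\qquad\text{where}\quad\Theta_aY=c\,\delta_a^\tau\, Y-\omega_aY^\perp .
\]
The volume density is $\ep^2J$. The tensor $\hh=\ep^2J\eta^{-1}$ decomposes as $\hh=\hh_0+\hh_2+\hh_3$, where $\hh_3=O(\ep^3)$ for bounded $Y$ and
\begin{equation}\label{eq:h}
\hh_0=\Omega\,\p_i\otimes\p_i,\qquad \hh_2=\ep^2\big(\Omega\,q(\xi,Y)\,\p_i\otimes\p_i+m^{ab}D_a\otimes D_b\big).
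\end{equation}
Note that $\hh_0$ and $\hh_2$ are \emph{even}, by which we mean invariant under $Y\mapsto-Y$.

Equation \eqref{eq:wm} reads $\mc{T}_g(u):=\nabla_\mu(\hh^{\mu\nu}\p_\nu u)=0$. For a symmetric $2$-tensor $G$ we define the $1$-form
\[
(\mc{D}G)_\alpha=\p_\mu\big(\hh^{\mu\nu}G_{\nu\alpha}\big)-\tfrac12\hh^{\mu\nu}\p_\alpha G_{\mu\nu}.
\]
By the Leibniz rule, for every map $u$ and every $G$ we have
\begin{equation}\label{eq:stress}
g\big(\mc{T}_g(u),\p_\alpha u\big)=\big(\mc{D}(u^*g)\big)_\alpha,\qquad \mc{D}G=\ep^2J\,\dv_\eta\big(G-\tfrac12(\tr_\eta G)\,\eta\big).
\end{equation}
Thus $\mc{D}(u^*g)=0$ is the conservation law for the stress-energy tensor.

\subsection{Compactification of the time axis}\label{subsec:comp}
We work in regions $\{\tau\geq\tau_0,\ \sigma\in\TT,\ Y\in\mc{K}\}$, where $\mc{K}$ is a closed disc or annulus, and the large constant $\tau_0$ may be increased finitely many times. Let $\mc{B}$ be the space of smooth functions on such a region which are bounded together with all derivatives. Let
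\[
\gamma(\tau,\sigma,Y)=\big(\tau^{-1},\,\tau \bmod 2\pi,\,\sigma,\,Y\big)\in[-\tau_0^{-1},\tau_0^{-1}]\times\TT^2\times\mc{K}.
\]
We denote the coordinates on the right by $(s,\tau,\sigma,Y)$. Let $\mc{A}\subset\mc{B}$ be the algebra of all $A=\hat A\circ\gamma$ with $\hat A$ smooth. It is closed under differentiation, since $\p_\tau$ corresponds to $\p_\tau-s^2\p_s$. A tensor belongs to one of these spaces if its components do. For example, $\hh_2\in\ep^2\mc{A}$ and $\hh_3\in\ep^3\mc{B}$.

We call $\hat A$ \emph{flat} if it vanishes to infinite order at $s=0$. In this case $\hat A\circ\gamma$ and all its derivatives are $O(\tau^{-k})$ for every $k$. Conversely, a function $A$ with this decay has the \emph{flat extension} given by $\hat A=A(s^{-1},\sigma,Y)$ for $s>0$ and $\hat A=0$ for $s\leq0$. In particular, $\ep^\ell\mc{B}\subset\mc{A}$ for every $\ell>0$.

The five-dimensional manifold
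\[
\mc{M}=[-\tau_0^{-1},\tau_0^{-1}]\times\TT^2\times\{|Y|\leq5\}
\]
will be embedded into the target. Inside the string, the solution will be the map $\gamma$, whose image spirals towards $\{s=0\}$.

\subsection{The building blocks}
Let
\[
\hat f=\tfrac12(1,\cos s,\sin s,\cos\tau,\sin\tau,\cos\sigma,\sin\sigma),\qquad
\hat\Phi_0=\big(W^{-4},\,W^{-3}\hat f\big)\in\CC\times\CC^7,
\]
and $\Phi_0=\hat\Phi_0\circ\gamma$. We can recover $W$ from the first two components of $\hat\Phi_0$, and then $\hat f$. Hence $\hat\Phi_0$ is an embedding on $\{Y\neq0\}$. Since $\hat f$ is a real unit vector,
\begin{equation}\label{eq:Phi0}
\begin{split}
|\hat\Phi_0|&=R(|Y|),\qquad\text{where } R(r)=(r^{-8}+r^{-6})^{\frac12},\\
\hat\Phi_0^*g_{\mathrm{e}}&=\big(16|Y|^{-10}+9|Y|^{-8}\big)|dY|^2+\tfrac14|Y|^{-6}\big(ds^2+d\tau^2+d\sigma^2\big).
\end{split}
\end{equation}

The first building block is a free wave with leading term $\Phi_0$.

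\begin{proposition}[The exterior]\label{prop:ext}
There is $T_0$ such that for every $T\geq T_0$ there is a smooth solution $\Phi^T=\Phi'+\Psi^T:\{t\geq T\}\setminus\Sigma\to\CC^8$ of $\Box\Phi^T=0$ with the following properties.
\begin{enumerate}
\item $\Phi'$ is independent of $T$ and supported in the tube. On the part of the tube where $|Y|\geq1$ we have $|\Phi'-\Phi_0|\lesa\ep^2$ and $|\p\Phi'|\lesa\ep^{-1}|Y|^{-4}$.
\item $\Psi^T(t)$ is smooth and compactly supported, $\p\Psi^T(t)\to0$ locally uniformly as $t\to\infty$, and
\[
\sup_{t\geq T}\big(\|\Psi^T(t)\|_{L^\infty}+\|\p\Psi^T(t)\|_{L^2\cap L^\infty}\big)\lesa e^{-3cT}.
\]
\item In the tube, $\Phi^T$ is the restriction of $\Phi:=\Phi^{T_0}$. On every annulus $\{\frac12\leq|Y|\leq K\}$ we have
\[
\Phi-\Phi_0-\ep^2\Phi_2\in\ep^{\frac52}\mc{B}
\]
for some $\Phi_2\in\mc{A}$. Each component of $\Phi_2$ has the same parity in $Y$ as the corresponding component of $\Phi_0$.
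\end{enumerate}
\end{proposition}

Let $\hat\Phi$ be the sum of $\hat\Phi_0$ and the flat extension of $\Phi-\Phi_0$. The second building block continues the stress-energy tensor of $\Phi$ into the string.

\begin{proposition}[The core]\label{prop:core}
There is $c_0=c_0(X)$ such that for $c>c_0$, and $\tau_0$ large, there are a Riemannian metric $\hat G$ on $\mc{M}$ and a smooth function $\lambda(Y)>0$, equal to $16|Y|^{-10}+9|Y|^{-8}$ for $|Y|\geq\frac12$, such that
\begin{enumerate}
\item $\hat G=\hat\Phi^*g_{\mathrm{e}}$ for $|Y|\geq2$,
\item the components $\hat G_{ij}-\lambda\delta_{ij}$ and $\hat G_{is}$ are flat,
\item $G=\gamma^*\hat G$ satisfies $\mc{D}G=0$.
\end{enumerate}
\end{proposition}

For the third building block, we identify a neighbourhood of $p$ in $N$ with $\RR^{\dim N}\supset\CC^8$, so that $p=0$. We call this neighbourhood \emph{the chart}, and let $B$ be the closed ball of radius $R(\frac52)$ about $p$ in it.

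\begin{proposition}[The target]\label{prop:target}
For $\tau_0$ large, there are an embedding $U:\mc{M}\to N$ and a smooth Riemannian metric $g$ on $N$ such that
\begin{enumerate}
\item $U=\hat\Phi$ for $|Y|\geq2$, and $g=g_{\mathrm{e}}$ on $B$,
\item on $\{\tau\geq2\tau_0,\ |Y|<4\}$, the map $U\circ\gamma$ is a wave map and $(U\circ\gamma)^*g=G$,
\item for some three-ball $D\subset\TT\times\{|Y|<1\}$, $U$ is homotopic relative to $\{|Y|\geq2\}$ to a map which takes values in the chart for $(\sigma,Y)\notin D$, and equals $w(\sigma,Y)$ for $(\sigma,Y)\in D$. Here $w:D/\p D\to N$ represents $\mathfrak{a}$.
\end{enumerate}
\end{proposition}

In (iii), $D$ carries the orientation induced from $\RR^3$, and base points are identified through the chart.

\subsection{Proof of Theorem \ref{thm:main}}
For large $T\in2\pi\NN$, define $u$ on $\{t\geq T\}$ by
\[
u=U\circ\gamma\ \text{ on }\{|Y|<4\},\qquad u=\Phi^T\ \text{ on the complement of }\{|Y|\leq3\}.
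\]
The two definitions agree on the overlap, so $u$ is smooth. It is a wave map on the first set by Proposition \ref{prop:target}. On the second set, \eqref{eq:Phi0} and Proposition \ref{prop:ext} give $|\Phi^T|\leq R(3)+O(e^{-2cT})<R(\frac52)$. Hence $\Phi^T$ takes values in the interior of $B$, where $g$ is Euclidean, and $u$ is a wave map there too. The data at time $T$ equal $(p,0)$ outside a ball. Since the chart is contractible, $u(T)$ represents $\mathfrak{a}$ by Proposition \ref{prop:target} (iii).

We turn to the energy. Fix $K\geq4$. On $\{|Y|\leq K\}$ the components of $u^*g$ are bounded, and $(u^*g)_{ij}\to\lambda\delta_{ij}$ as $\tau\to\infty$. As $dY=\ep^{-1}dy+cYd\tau$, it follows that
\[
\ep^2u^*g-\lambda(Y)|dy|^2\to0
\]
uniformly, in Cartesian components. On $\Sigma$ the form $dy^i$ is dual to $n_i$, and the identity $\eta^{-1}(dt,dt)=-1$ shows that the time components satisfy $(n_1^0)^2+(n_2^0)^2=\Omega^{-1}-1$. Therefore the squares of the Euclidean lengths of $n_1$ and $n_2$ add up to $2\Omega^{-1}$, and
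\begin{equation}\label{eq:density}
\ep^2e(u)-\Omega^{-1}\lambda(Y)\to0\qquad\text{uniformly on }\{|Y|\leq K\}\text{ as }\tau\to\infty .
\end{equation}
On a time slice of the tube we have $dx=(1+O(|y|))\,\Omega\,d\sigma dy$ and $\ep=(1+O(|y|))e^{-ct}$. Hence the contribution of $\{|Y|\leq K\}$ to $\int e(u)\zeta\,dx$ is
\[
\int_{|Y|\leq K}\lambda\,dY\int_\TT\zeta\big(X(t,\sigma)\big)\,d\sigma+o(1).
\]
Outside this set, the energy of $\Phi'$ is $O(K^{-6})$, and the local energy of $\Psi^T$ tends to zero. Letting $K\to\infty$ we obtain \eqref{eq:conc} with $\kappa=\int_{\RR^2}\lambda\,dY$. In particular $E(u)\geq2\pi\kappa$.

In the tube $u$ does not depend on $T$, and the total energy of $\Psi^T$ is $O(e^{-6cT})$. So the same computation at $t=T$ shows that $E(u)\to2\pi\kappa$ as $T\to\infty$. Finally, \eqref{eq:density} and Proposition \ref{prop:ext} give $\|\p u(t)\|_{L^\infty}\approx e^{ct}$. Since $X$ is $2\pi$-periodic in time, the map $u(T+\cdot,\cdot)$ has all the required properties if $T$ is large. \qed

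\section{Free waves which are singular on the string}\label{sec:ext}

In this section we prove Proposition \ref{prop:ext}, using the coordinates $(\xi,y)$ and writing $z=y^1+iy^2=|y|e^{i\vartheta}$. We treat each component of $\Phi_0$ separately. It has the form $\ep^kA(\xi)z^{-k}$ with $k\in\{3,4\}$ and $A\in\mc{A}$.

\subsection{The formal solution}
We have
\[
-\Box=\Delta_y+\mc{R},\qquad \mc{R}=J^{-1}\nabla_yJ\cdot\nabla_y+J^{-1}D_aJh^{ab}D_b .
\]
By \eqref{eq:J}, $\nabla_yJ$ vanishes at $y=0$. Hence $\mc{R}$ is a polynomial in the \emph{tangential} vector fields $\p_a$ and $y^i\p_{y^j}$, with smooth periodic coefficients. Taylor expansion in $y$ gives $\mc{R}\sim\sum_{l\geq0}\mc{R}_l$, where $\mc{R}_l$ raises the homogeneity in $y$ by $l$, and
\[
\mc{R}_0=\nabla_yq\cdot\nabla_y+\Omega^{-1}m^{ab}D_aD_b .
\]

For $d\in\ZZ$, let $\mc{H}_d$ be the space of finite sums of functions
\[
\ep^kA'(\xi)\,|y|^d(\log|y|)^le^{ij\vartheta},\qquad A'\in\mc{A},\quad l\geq0,\quad j\in\ZZ .
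\]
Then $\mc{R}_l:\mc{H}_d\to\mc{H}_{d+l}$. Moreover, $\Delta_y:\mc{H}_{d+2}\to\mc{H}_d$ is onto, because for fixed $j$ it acts on polynomials in $\log|y|$ as a nonzero differential operator with constant coefficients. Starting from $\phi_{-k}=\ep^kAz^{-k}$ and $\phi_{1-k}=0$, we can therefore find $\phi_d\in\mc{H}_d$ with
\[
\Delta_y\phi_d=-\sum_{l=0}^{d+k-2}\mc{R}_l\phi_{d-2-l},\qquad d\geq2-k .
\]
We make the first step explicit. The function $\mc{R}_0\phi_{-k}$ is a combination of $z^{-k}$ and $\bar zz^{-k-1}$, with coefficients in $\ep^k\mc{A}$. Since $\Delta_y(\bar zz^{1-k})=4(1-k)z^{-k}$ and $\Delta_y(\bar z^2z^{-k})=-8k\bar zz^{-k-1}$, we may take
\begin{equation}\label{eq:phi2}
\phi_{2-k}=\ep^2\big(A_1(\xi)\overline{W}W^{1-k}+A_2(\xi)\overline{W}^2W^{-k}\big),\qquad A_1,A_2\in\mc{A}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:ext}}
Let $\chi\in C_0^\infty(\{|y|<1\})$ equal $1$ near the origin. If $r_d\leq r_0$ tends to zero fast enough, then, as in Borel's lemma, the sum $\phi'=\sum_{d\geq-k}\chi(y/r_d)\phi_d$ satisfies
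\begin{equation}\label{eq:borel}
\Big|V_1\cdots V_l\Big(\phi'-\sum_{d<M}\phi_d\Big)\Big|\lesa_{l,M}\ep^k|y|^{M-\frac12}
\end{equation}
in the tube, for all $M$ and all tangential vector fields $V_1,\ldots,V_l$. Together with \eqref{eq:phi2}, this proves (i).

By \eqref{eq:borel} and the recursion, $\Box\phi'$ vanishes to infinite order on $\Sigma$. It extends to a smooth function $\mc{E}$ which is supported in $\{|x|\leq L\}$, and all of whose Cartesian derivatives are $O(e^{-kct})$. Let $\chi_0$ be smooth with $\chi_0(t)=0$ for $t\leq-1$ and $\chi_0(t)=1$ for $t\geq0$, let $\mc{E}^T=\chi_0(t-T+2L)\mc{E}$, and define
\[
\psi^T(t,x)=-\frac1{4\pi}\int_{\RR^3}\frac{\mc{E}^T(t-|x-x'|,x')}{|x-x'|}\,dx' .
\]
Then $\Box(\phi'+\psi^T)=0$ on $\{t\geq T\}\setminus\Sigma$. Part (ii) follows from this formula and the energy inequality. For $t\geq T$ and $|x|\leq L$ the cutoff plays no role. Hence in this region $\psi^T$ is independent of $T$, and all its derivatives are $O(e^{-kct})$.

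On an annulus $\{\frac12\leq|Y|\leq K\}$, the coordinate vector fields of $(\xi,Y)$ are combinations of tangential vector fields with coefficients in $\mc{B}$. So (iii) follows from \eqref{eq:phi2} and \eqref{eq:borel} with $M=3-k$, because $k\geq3$. \qed

\section{The conservation law inside the string}\label{sec:core}

In this section we solve the underdetermined linear equation $\mc{D}H=F$ for tensors $H$ with compact support in $Y$. Let $\mc{D}_0$ and $\mc{D}_2$ be defined like $\mc{D}$, with $\hh_0$ and $\hh_2$ in place of $\hh$. Explicitly,
\begin{equation}\label{eq:D0}
(\mc{D}_0H)_j=\Omega\big(\p_iH_{ij}-\tfrac12\p_jH_{ii}\big),\qquad (\mc{D}_0H)_a=\Omega\big(\p_iH_{ia}-\tfrac12\p_aH_{ii}\big).
\end{equation}
The operator $\mc{D}_0$ has a large cokernel, which we reach by applying $\mc{D}_2$ to the kernel of $\mc{D}_0$. This costs two powers of $\ep$.

\subsection{Three elementary equations}
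Given $r>0$, we fix a smooth radial function $\rho(Y)$ with $\int\rho\,dY=1$ which is positive for $|Y|<r$ and vanishes for $|Y|\geq r$. For $z(\xi)\in\RR^2$ we let $\nabla_az=\p_az+\omega_az^\perp$ and
\[
\mc{J}z=m^{ab}\nabla_a\nabla_bz-\Omega\,q''z,
\]
where $q''$ is the Hessian of $q(\xi,\cdot)$. This is the Jacobi operator of $\Sigma$. It does not depend on $c$.

\begin{lemma}\label{lem:elem}\leavevmode
\begin{enumerate}
\item If $F$ is supported in $\{|Y|\leq r\}$ and $\int F\,dY=0$, then $F=\p_iv_i$ with $v$ supported in $\{|Y|\leq r\}$. If $F$ belongs to $\ep^\ell\mc{A}$ or $\ep^\ell\mc{B}$, then so does $v$.
\item Let $\ell>0$ and $\theta\in\RR$. If $F$ belongs to $\ep^\ell\mc{A}$ or $\ep^\ell\mc{B}$, then $(\p_\tau+\theta\p_\sigma)v=F$ has a solution in the same space.
\item There is $c_0=c_0(X)>0$ such that for $c>c_0$, $\ell\geq1$ and $F(\xi)\in\ep^\ell\mc{B}$, the equation $\mc{J}z=F$ has a solution $z\in\ep^\ell\mc{B}$.
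\end{enumerate}
\end{lemma}
\begin{proof}
For (i) we use Bogovskii's formula \cite{Bogovskii},
\[
v(Y)=\int_{\RR^2}\int_0^1Z\,F(Y-\beta Z)\,\rho\big(Y+(1-\beta)Z\big)\,d\beta\,dZ .
\]
The divergence of the integrand is $-\p_\beta\big[F(Y-\beta Z)\rho(Y+(1-\beta)Z)\big]$, so $\p_iv_i=F-\rho\int F\,dY$. The claim on the support follows from convexity of the disc.

For (ii) take $v=-\int_0^\infty F(\tau+\beta,\sigma+\theta\beta)\,d\beta$. The claim for $\mc{B}$ is clear. If $F=\ep^\ell\hat A\circ\gamma$, then $-\ep^{-\ell}v$ is the composition with $\gamma$ of
\[
\int_0^\infty e^{-\ell c\beta}\hat A\Big(\frac{s}{1+\beta s},\tau+\beta,\sigma+\theta\beta\Big)\,d\beta .
\]
This is smooth for $s\geq0$, and so it has a smooth extension to $s<0$.

For (iii), note that $\mc{J}$ is the sum of $\p_\sigma^2-\p_\tau^2$ and lower order terms with periodic coefficients. Its propagator on $H^1(\TT)\times L^2(\TT)$ is thus $O(e^{c_0|\tau-\tau'|})$ for some $c_0>0$. If $\ell c>c_0$, the solution with zero data at $\tau=\tau_1$ is $O(\ep^\ell)$ in this norm for $\tau\leq\tau_1$, uniformly in $\tau_1$. The commutator $[\mc{J},\p_\sigma^k]z$ is controlled by the $H^1\times L^2$ norms of $\p_\sigma^lz$ with $l<k$. By induction the same bound holds for all $\p_\sigma^kz$, and by the equation it holds for all derivatives. Now let $\tau_1\to\infty$ along a subsequence.
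\end{proof}

From now on we assume that $c>c_0$.

\subsection{Solving to leading order}

\begin{lemma}\label{lem:lead}
Let $\ell\geq2$, and let $F\in\ep^\ell\mc{B}$ be a $1$-form supported in $\{|Y|\leq r\}$. Then there is a symmetric tensor $H\in\ep^{\ell-2}\mc{B}$, supported in $\{|Y|\leq r\}$, with
\[
\mc{D}H-F\in\ep^{\ell+1}\mc{B}.
\]
Moreover, we can arrange the following.
\begin{enumerate}
\item If $\ell=2$, $F\in\ep^2\mc{A}$ and $\int F_j\,dY=0$, then $H\in\mc{A}$ and $H_{ij}\in\ep^2\mc{B}$.
\item If $F_j=0$ and $\int F_a\,dY=0$, then $H\in\ep^\ell\mc{B}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The tensor $H$ is a sum of five terms $H'+H''$, with
\[
H'\in\ep^{\ell-2}\mc{B},\qquad\mc{D}_0H'=0,\qquad H''\in\ep^\ell\mc{B}.
\]
For such a term, $\mc{D}(H'+H'')=\mc{D}_2H'+\mc{D}_0H''$ modulo $\ep^{\ell+1}\mc{B}$. After each step we subtract $\mc{D}_2H'+\mc{D}_0H''$ from $F$ and keep the name $F$. Components which are not mentioned are zero. By \eqref{eq:h},
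\begin{gather*}
\hh_2^{ab}=\ep^2m^{ab},\qquad\hh_2^{ai}=\ep^2m^{ab}(\Theta_bY)^i,\\
\hh_2^{ij}=\ep^2\big(\Omega q\,\delta^{ij}+m^{ab}(\Theta_aY)^i(\Theta_bY)^j\big).
\end{gather*}

\emph{Step 1: The normal force.} We displace the string. For $Z(\xi)\in\RR^2$ let
\[
H'_{ij}=(Z\cdot\nabla\rho)\,\delta_{ij},\qquad H'_{ia}=\rho\,\p_aZ^i .
\]
Then $\mc{D}_0H'=0$ by \eqref{eq:D0}. Integration by parts gives
\[
\int(\mc{D}_2H')_j\,dY=\p_a\int\hh_2^{a\nu}H'_{\nu j}\,dY+\frac12\int\p_j\hh_2^{\mu\nu}H'_{\mu\nu}\,dY,
\]
and
\begin{align*}
\int\hh_2^{a\nu}H'_{\nu j}\,dY&=\ep^2m^{ab}\big((\p_b-\Theta_b)Z\big)^j,\\
\frac12\int\p_j\hh_2^{\mu\nu}H'_{\mu\nu}\,dY&=\ep^2\big(m^{ab}\Theta_a^{\mathsf{T}}(\p_b-\Theta_b)Z-\Omega q''Z\big)^j .
\end{align*}
Now $(\p_b-\Theta_b)(\ep^{-1}z)=\ep^{-1}\nabla_bz$ and $(\p_a+\Theta_a^{\mathsf{T}})(\ep z)=\ep\nabla_az$. With $Z=\ep^{-1}z$ we therefore obtain
\[
\int(\mc{D}_2H')_j\,dY=\ep\,(\mc{J}z)^j .
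\]
By Lemma \ref{lem:elem} (iii), there is $z\in\ep^{\ell-1}\mc{B}$ for which this equals $\int F_j\,dY$. So we may assume that $\int F_j\,dY=0$.

\emph{Step 2: The torque.} Let $H'_{i\tau}=v(\xi)\big((\nabla\rho)^\perp\big)^i$. Again $\mc{D}_0H'=0$. This tensor is invariant under rotations of $Y$. In particular it is even, so that $\int(\mc{D}_2H')_j\,dY=0$. For the vector field $Z=Y^\perp\cdot\nabla_Y$ we have
\[
(\mc{D}_2H')(Z)=\p_\mu\big(\hh_2^{\mu\nu}H'_{\nu j}Z^j\big)-\tfrac12\hh_2^{\mu\nu}(\mc{L}_ZH')_{\mu\nu},
\]
and the Lie derivative vanishes. Hence $\int(\mc{D}_2H')(Z)\,dY=2\p_\tau(\ep^2v)$. By Lemma \ref{lem:elem} (ii), we may assume in addition that $\int(Y^1F_2-Y^2F_1)\,dY=0$.

\emph{Step 3: The vertical components.} By Lemma \ref{lem:elem} (i) and Step 1, $F_j=\p_iA_{ij}$. By Step 2, $A_{12}-A_{21}$ has mean zero, so it equals $\p_iv_i$. Then
\[
S_{1j}=A_{1j}-\p_2v_j,\qquad S_{2j}=A_{2j}+\p_1v_j
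\]
defines a symmetric matrix with $\p_iS_{ij}=F_j$. Let
\[
H'_{ab}=-\tfrac12\ep^{-2}(\tr S)\,m_{ab},\qquad H''_{ij}=\Omega^{-1}\big(S_{ij}-\tfrac12(\tr S)\delta_{ij}\big).
\]
Then $\mc{D}_0H'=0$, $(\mc{D}_2H')_j=\frac12\p_j\tr S$ and $(\mc{D}_0H'')_j=F_j-\frac12\p_j\tr S$. So we may assume that $F_j=0$.

\emph{Step 4: Energy and momentum along the string.} For functions $v_\pm(\xi)$ let
\begin{equation}\label{eq:null}
H'=\ep^{-2}\rho\sum_\pm v_\pm\,(d\tau\pm d\sigma)^2 .
\end{equation}
Then $\mc{D}_0H'=0$ and $m^{ab}H'_{ab}=0$. Consequently $(\mc{D}_2H')_j=0$ and
\begin{equation}\label{eq:null2}
\Big(\int(\mc{D}_2H')_a\,dY\Big)d\xi^a=-\sum_\pm\big((\p_\tau\mp\p_\sigma)v_\pm\big)\,(d\tau\pm d\sigma).
\end{equation}
By Lemma \ref{lem:elem} (ii), we may assume that also $\int F_a\,dY=0$.

\emph{Step 5: The horizontal components.} By Lemma \ref{lem:elem} (i) there is $H''_{ia}$ with $\Omega\,\p_iH''_{ia}=F_a$, that is, $\mc{D}_0H''=F$.

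This proves the main claim. In case (i), Step 1 is not needed. The remaining steps preserve the class $\ep^2\mc{A}$ of $F$, and they have $H'\in\mc{A}$ and $H'_{ij}=0$. In case (ii), only Step 5 is needed.
\end{proof}

\subsection{Solving exactly}
Once the error is small enough, we can remove it by transporting momentum and angular momentum along the tube and applying Belinfante's symmetrisation \cite{Belinfante}.

\begin{lemma}\label{lem:exact}
Let $F\in\ep^{\frac52}\mc{B}$ be a $1$-form supported in $\{|Y|\leq r\}$. Then $F=\mc{D}H$ for a symmetric tensor $H\in\ep^{\frac12}\mc{B}$ supported in $\{|Y|\leq r\}$.
\end{lemma}
\begin{proof}
After applying Lemma \ref{lem:lead} with $\ell=\frac52$ and $\ell=\frac72$, we may assume that $F\in\ep^{\frac92}\mc{B}$. In the rest of this proof, Greek indices refer to Cartesian coordinates, while the spaces $\ep^\ell\mc{B}$ keep their meaning. Then $\p_\mu$ maps $\ep^\ell\mc{B}$ into $\ep^{\ell-1}\mc{B}$, and the components $f^\nu$ of the vector field dual to $(\ep^2J)^{-1}F$ belong to $\ep^{\frac32}\mc{B}$.

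Let $V$ be the coordinate vector field $\p_\tau$ of the system $(\xi,Y)$, so that $V^\mu\in\mc{B}$. For a function $\varphi\in\ep^{\frac32}\mc{B}$ define
\[
\mc{I}\varphi=-\frac1{\ep^2J}\int_\tau^\infty(\ep^2J\varphi)(\tau',\sigma,Y)\,d\tau'\in\ep^{\frac32}\mc{B}.
\]
Since $\ep^2J$ is the volume density, $\p_\mu(V^\mu\mc{I}\varphi)=\varphi$. Let
\begin{gather*}
P^\nu=\mc{I}f^\nu,\qquad M^{\mu\nu}=\mc{I}\big(V^\mu P^\nu-V^\nu P^\mu\big),\\
S^{\mu\nu}=\tfrac12\big(V^\mu P^\nu+V^\nu P^\mu\big)-\tfrac12\p_\alpha\big(V^\mu M^{\nu\alpha}+V^\nu M^{\mu\alpha}\big).
\end{gather*}
The tensor $S$ is symmetric, belongs to $\ep^{\frac12}\mc{B}$, and is supported in $\{|Y|\leq r\}$. We have $\p_\mu\p_\alpha(V^\nu M^{\mu\alpha})=0$ by antisymmetry, and $\p_\mu\p_\alpha(V^\mu M^{\nu\alpha})=\p_\alpha(V^\nu P^\alpha)-f^\nu$. Hence $\p_\mu S^{\mu\nu}=f^\nu$. Let $H=S-\frac12(\tr_\eta S)\eta$, with lowered indices. In four dimensions $H-\frac12(\tr_\eta H)\eta=S$, so $\mc{D}H=F$ by \eqref{eq:stress}. The components of $H$ in the coordinates $(\xi,Y)$ also belong to $\ep^{\frac12}\mc{B}$.
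\end{proof}

\subsection{Proof of Proposition \ref{prop:core}}
In view of \eqref{eq:Phi0}, we can choose smooth positive radial functions $\lambda,\lambda'$ on $\RR^2$ such that
\[
\hat G_0=\lambda(Y)|dY|^2+\lambda'(Y)\big(ds^2+d\tau^2+d\sigma^2\big)
\]
equals $\hat\Phi_0^*g_{\mathrm{e}}$ for $|Y|\geq\frac12$. The tensor $G_0=\gamma^*\hat G_0$ is even, and $\mc{D}_0G_0=0$ by \eqref{eq:D0}. Let $\chi(Y)$ be a smooth radial function which vanishes for $|Y|\leq\frac12$ and equals $1$ for $|Y|\geq\frac34$, and set
\[
\hat G'=\hat G_0+\chi\big(\hat\Phi^*g_{\mathrm{e}}-\hat\Phi_0^*g_{\mathrm{e}}\big),\qquad G'=\gamma^*\hat G' .
\]

\emph{Removing the main error.} For $|Y|\geq\frac34$ we have $G'=\Phi^*g_{\mathrm{e}}$, and hence $\mc{D}G'=0$ by \eqref{eq:stress}. By Proposition \ref{prop:ext} (iii), $G'=G_0+\ep^2G_2$ modulo $\ep^{\frac52}\mc{B}$, with an even tensor $G_2\in\mc{A}$. Therefore
\[
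\mc{D}G'-F\in\ep^{\frac52}\mc{B},\qquad\text{where}\quad F=\mc{D}_2G_0+\mc{D}_0(\ep^2G_2)\in\ep^2\mc{A}.
\]
This remains true if we multiply $F$ by a radial cutoff which equals $1$ on the support of $\mc{D}G'$. So we may assume that $F$ is supported in $\{|Y|\leq1\}$. As $F$ is an even $1$-form, $\int F_j\,dY=0$. Lemma \ref{lem:lead} (i) now gives $H^0\in\mc{A}$, supported in $\{|Y|\leq1\}$, with
\[
H^0_{ij}\in\ep^2\mc{B},\qquad\mc{D}(G'+H^0)\in\ep^{\frac52}\mc{B}.
\]

\emph{Restoring positivity.} The tensor $H^0$ is not small, and we compensate for this by adding waves which run along the string. Take $\rho$ with $r=2$, and let
\[
H^+=\rho\sum_\pm P_\pm\,(d\tau\pm d\sigma)^2,\qquad P_\pm=c\int_0^\infty e^{-2c\beta}\,\Omega(\tau+\beta,\sigma\mp\beta)\,d\beta .
\]
The functions $P_\pm$ are periodic and positive. The tensor $H^+$ is of the form \eqref{eq:null} with $v_\pm=\ep^2P_\pm$, and $(\p_\tau\mp\p_\sigma)v_\pm=-c\,\Omega\ep^2$. By \eqref{eq:null2}, the $1$-form $\mc{D}_2H^+$ is horizontal, with integral $2c\,\Omega\ep^2d\tau$ over $Y$. On the other hand, by \eqref{eq:D0},
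\[
\mc{D}_0\big(-\ep^2\rho\,|dY|^2\big)=-2c\,\Omega\ep^2\rho\,d\tau .
\]
Lemma \ref{lem:lead} (ii) applies to the sum of these two forms. We obtain $\tilde H\in\ep^2\mc{B}$, supported in $\{|Y|\leq2\}$, such that $\mc{D}(H^++\tilde H)\in\ep^3\mc{B}$.

\emph{Conclusion.} Let $\Lambda>0$. By the above and Lemma \ref{lem:exact}, there is $H^1\in\ep^{\frac12}\mc{B}$, supported in $\{|Y|\leq2\}$, such that
\[
G=G'+H^0+\Lambda H^++H^1
\]
satisfies $\mc{D}G=0$. We extend $H^0$, $H^+$ and $H^1$ componentwise to tensors on $\mc{M}$ which do not involve $ds$. For $H^1$ and $H^0_{ij}$ we use the flat extension, and for $H^+$ the extension which is independent of $s$. After multiplication by a cutoff, we may assume that $\hat H^0$ is supported in $\{|Y|\leq\frac32\}$. Then $\hat G=\hat G'+\hat H^0+\Lambda\hat H^++\hat H^1$ has the properties (i)--(iii).

At $s=0$ we have $\hat G=\hat G_0+\hat H^0+\Lambda\hat H^+$. The form $\hat H^+$ is nonnegative. On the support of $\hat H^0$ its kernel is spanned by $\p_s,\p_1,\p_2$, and on this subspace $\hat G_0+\hat H^0=\hat G_0$ is positive definite. By compactness, $\hat G$ is positive definite on $\{s=0\}$ if $\Lambda$ is large. After increasing $\tau_0$, it is positive definite on $\mc{M}$. \qed

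\section{The target manifold}\label{sec:target}

It remains to prove Proposition \ref{prop:target}. We first embed $(\mc{M},\hat G)$ isometrically into $N$, and then remove the normal part of the equation by a conformal change of the metric.

\subsection{The embedding}
We define a smooth map $U_0:\mc{M}\to N$ as follows. For $|Y|\geq\frac12$ let $U_0=\hat\Phi_0$. The complement of $B$ in the chart is homotopy equivalent to a sphere of dimension at least $15$. Hence $U_0$ extends to $\{\frac14\leq|Y|\leq\frac12\}$, with values in this complement, in such a way that it equals a constant $p'$ near $\{|Y|=\frac14\}$. Choose a ball $D\subset\TT\times\{|Y|<\frac14\}$ and a smooth map $w:D\to N\setminus B$ which equals $p'$ near $\p D$ and represents $\mathfrak{a}$. This is possible because $\dim N\geq5$. For $|Y|\leq\frac14$, let $U_0=w(\sigma,Y)$ if $(\sigma,Y)\in D$, and $U_0=p'$ otherwise.

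The map $U_0$ is an embedding on $\{|Y|\geq\frac12\}$, and $\dim N>2\dim\mc{M}$. By Whitney's general position theorem \cite[Chapter 2]{Hirsch}, an arbitrarily small perturbation in $\{|Y|<1\}$ turns it into an embedding $U_1$ of $\mc{M}$. Let
\[
U=U_1+\chi_1(Y)\big(\hat\Phi-\hat\Phi_0\big),
\]
where $\chi_1$ is smooth with $\chi_1=0$ for $|Y|\leq1$ and $\chi_1=1$ for $|Y|\geq\frac32$, and the sum is taken in the chart. The added term is flat. So after increasing $\tau_0$, the map $U$ is an embedding and $U(\{|Y|\leq2\})$ is disjoint from $B$. Property (iii) of Proposition \ref{prop:target} holds by construction. From now on we identify $\mc{M}$ with its image.

Let $g_0$ be a metric on $N$ which is Euclidean on the unit ball of the chart. This ball contains $B$ and $\mc{M}\cap\{|Y|\geq2\}$ in its interior. We identify a tubular neighbourhood of the interior of $\mc{M}$ with a neighbourhood of the zero section in its $g_0$-normal bundle, and denote the projection by $\pi$. The tensor $g_0+\pi^*(\hat G-U^*g_0)$ is positive definite along the zero section. After shrinking the neighbourhood, it is positive definite on all of it. Let $0\leq\zeta\leq1$ be smooth and compactly supported in this neighbourhood, with $\zeta=0$ on $B$ and $\zeta=1$ near $\mc{M}\cap\{|s|\leq(2\tau_0)^{-1},\ |Y|\leq2\}$. Then
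\[
g_1=g_0+\zeta\,\pi^*\big(\hat G-U^*g_0\big)
\]
is a Riemannian metric on $N$. By Proposition \ref{prop:core} (i), it induces $\hat G$ on $\mc{M}\cap\{|s|\leq(2\tau_0)^{-1}\}$. Moreover, it is Euclidean on $B$ and near those points of this set where $2<|Y|<4$.

\subsection{Proof of Proposition \ref{prop:target}}
Consider $u=U\circ\gamma$ on $\{\tau\geq2\tau_0,\ |Y|<4\}$. We have $u^*g_1=G$, and $\hh^{\mu\nu}G_{\mu\nu}=2\Omega\lambda+o(1)$ is bounded from below if $\tau_0$ is large. Define a field of covectors along $u$ by
\[
\vartheta=\frac{2}{\hh^{\mu\nu}G_{\mu\nu}}\;g_1\big(\mc{T}_{g_1}(u),\,\cdot\,\big).
\]
It has the following four properties.

First, $\vartheta=0$ for $|Y|\geq2$, because $\Box\Phi=0$.

Second, $\vartheta(\p_\alpha u)=0$, by \eqref{eq:stress} and Proposition \ref{prop:core} (iii).

Third, $\vartheta=\hat\vartheta\circ\gamma$ for a smooth section $\hat\vartheta$ of $T^*N|_{\mc{M}}$. Indeed, $\hh\in\mc{A}$, and the coordinate derivatives correspond under $\gamma$ to smooth vector fields on $\mc{M}$.

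Fourth, the function $A=\vartheta(\p_s)$ and all its derivatives are $O(\tau^{-k})$ for every $k$. To see this, note that, since $U$ is isometric,
\[
g_1\big(\mc{T}_{g_1}(u),\p_s\big)=\p_\mu\big(\hh^{\mu\nu}\hat G(\p_\nu\gamma,\p_s)\big)-\tfrac12\hh^{\mu\nu}(\p_s\hat G)(\p_\mu\gamma,\p_\nu\gamma).
\]
Modulo $\ep^2\mc{B}$, the right hand side equals $\Omega\,\big(\p_i\hat G_{is}-\frac12\p_s\hat G_{ii}\big)\circ\gamma$, and the expression in brackets is flat by Proposition \ref{prop:core} (ii).

The last property is needed because successive sheets of the image of $\gamma$ accumulate in the direction of $\p_s$. Let $\hat A$ be the flat extension of $A$, and define
\[
\varphi_0=s^2\hat A\,\sin\big(\tau-s^{-1}\big)\quad\text{for }s>0,\qquad\varphi_0=0\quad\text{for }s\leq0 .
\]
This is a smooth function on $\mc{M}$. On the image of $\gamma$ it vanishes, and $\p_s\varphi_0=\hat A$ there. For a normal vector $v$ at a point $\mathfrak{m}\in\mc{M}$, let
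\[
\varphi(\mathfrak{m},v)=\zeta(\mathfrak{m},v)\big(\varphi_0(\mathfrak{m})+\hat\vartheta_{\mathfrak{m}}(v)\big),
\]
and extend $\varphi$ by zero to a smooth function on $N$. Then $\varphi=0$ on $B$ and $\varphi\circ u=0$. Along $u$, the tangent space of $N$ is spanned by the vectors $\p_\alpha u$, the vector $\p_s$, and the normal space of $\mc{M}$. On each of these, $d\varphi$ agrees with $\zeta\vartheta$. By the first property, $\zeta\vartheta=\vartheta$. Hence $d\varphi=\vartheta$ along $u$.

Finally, let $g=e^\varphi g_1$. Then $g=g_{\mathrm{e}}$ on $B$, and $u^*g=G$. Since $d\varphi(\p_\alpha u)=0$, the formula for the Levi-Civita connection of a conformal metric gives
\[
g_1\big(\mc{T}_g(u),\,\cdot\,\big)=g_1\big(\mc{T}_{g_1}(u),\,\cdot\,\big)-\tfrac12\,\hh^{\mu\nu}G_{\mu\nu}\,d\varphi=0 .
\]
Thus $u$ is a wave map into $(N,g)$. This completes the proof of Proposition \ref{prop:target}, and with it the proof of Theorem \ref{thm:main}. \qed

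\begin{thebibliography}{99}

\bibitem{BE}
P. Baird and J. Eells, \emph{A conservation law for harmonic maps}, Geometry Symposium, Utrecht 1980, Lecture Notes in Math., vol. 894, Springer, 1981, pp.~1--25.

\bibitem{Belinfante}
F.~J. Belinfante, \emph{On the current and the density of the electric charge, the energy, the linear momentum and the angular momentum of arbitrary fields}, Physica \textbf{7} (1940), 449--474.

\bibitem{BCT}
P. Bizo\'n, T. Chmaj, and Z. Tabor, \emph{Dispersion and collapse of wave maps}, Nonlinearity \textbf{13} (2000), 1411--1423.

\bibitem{Bogovskii}
M.~E. Bogovskii, \emph{Solution of the first boundary value problem for an equation of continuity of an incompressible medium}, Dokl. Akad. Nauk SSSR \textbf{248} (1979), 1037--1040.

\bibitem{BD}
A. Bonk and R. Donninger, \emph{Future stability of large-data wave maps in energy-supercritical dimensions}, preprint: \texttt{arXiv:2603.01924} (2026).

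\bibitem{CH}
T. Candy and S. Herr, \emph{On the division problem for the wave maps equation}, Ann. PDE \textbf{4} (2018), Paper No.~17.

\bibitem{CHS}
X. Chen, J. Holmer, and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, preprint: \texttt{arXiv:2611.17291} (2026).

\bibitem{CK}
E. Chiodaroli and J. Krieger, \emph{A class of large global solutions for the wave-map equation}, \texttt{arXiv:1504.05051} (2015).

\bibitem{Colbrook}
M.~J. Colbrook, \emph{Harmonic spheres and singularities of critical wave maps}, preprint: \texttt{arXiv:2612.25611} (2026).

\bibitem{CJ}
M. Czubak and R.~L. Jerrard, \emph{Topological defects in the abelian Higgs model}, Discrete Contin. Dyn. Syst. \textbf{35} (2015), 1933--1968.

\bibitem{dPJM}
M. del Pino, R.~L. Jerrard, and M. Musso, \emph{Interface dynamics in semilinear wave equations}, Comm. Math. Phys. \textbf{373} (2020), 971--1009.

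\bibitem{Derrick}
G.~H. Derrick, \emph{Comments on nonlinear wave equations as models for elementary particles}, J. Math. Phys. \textbf{5} (1964), 1252--1254.

\bibitem{DL}
B. Dodson and A. Lawrie, \emph{Scattering for radial, semi-linear, super-critical wave equations with bounded critical norm}, Arch. Ration. Mech. Anal. \textbf{218} (2015), 1459--1529.

\bibitem{Donninger}
R. Donninger, \emph{On stable self-similar blowup for equivariant wave maps}, Comm. Pure Appl. Math. \textbf{64} (2011), 1095--1147.

\bibitem{DM}
R. Donninger and F. Moscatelli, \emph{Blowup stability of wave maps without symmetry}, preprint: \texttt{arXiv:2601.19516} (2026).

\bibitem{DJKM}
T. Duyckaerts, H. Jia, C. Kenig, and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. \textbf{27} (2017), 798--862.

\bibitem{DKMM}
T. Duyckaerts, C. Kenig, Y. Martel, and F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. \textbf{391} (2022), 779--871.

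\bibitem{EM}
M. Engelstein and D. Mendelson, \emph{Non-uniqueness of bubbling for wave maps}, Ars Inven. Anal. (2022).

\bibitem{Grinis}
R. Grinis, \emph{Quantization of time-like energy for wave maps into spheres}, Comm. Math. Phys. \textbf{352} (2017), 641--702.

\bibitem{Hirsch}
M.~W. Hirsch, \emph{Differential topology}, Graduate Texts in Mathematics, vol.~33, Springer, 1976.

\bibitem{JL}
J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem{Jerrard}
R.~L. Jerrard, \emph{Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space}, Anal. PDE \textbf{4} (2011), 285--340.

\bibitem{JNO}
R.~L. Jerrard, M. Novaga, and G. Orlandi, \emph{On the regularity of timelike extremal surfaces}, \texttt{arXiv:1211.3162} (2012).

\bibitem{KT}
T.~W.~B. Kibble and N. Turok, \emph{Self-intersection of cosmic strings}, Phys. Lett. B \textbf{116} (1982), 141--143.

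\bibitem{NT}
L. Nguyen and G. Tian, \emph{On smoothness of timelike maximal cylinders in three dimensional vacuum spacetimes}, \texttt{arXiv:1201.5183} (2012).

\bibitem{Shatah}
J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. \textbf{41} (1988), 459--469.

\bibitem{ST}
J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. \textbf{298} (2010), 231--264.

\bibitem{Tao2001}
T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. \textbf{224} (2001), 443--544.

\bibitem{Tao2016}
T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE \textbf{9} (2016), 1999--2030.

\bibitem{Tataru2001}
D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. \textbf{123} (2001), 37--77.

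\bibitem{Tataru2005}
D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. \textbf{127} (2005), 293--377.

\bibitem{Topping}
P. Topping, \emph{Rigidity in the harmonic map heat flow}, J. Differential Geom. \textbf{45} (1997), 593--610.

\end{thebibliography}
\end{document}
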